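\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\usepackage[margin=1in]{geometry}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{remark}[thrm]{Remark}
\numberwithin{equation}{section}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\W{\mathcal{W}}
\def\G{\mathcal{G}}
\def\Var{\operatorname{Var}}
\def\ei{\mathrm{ei}}
\def\es{\mathrm{es}}
\def\pf{\noindent\textbf{Proof:} }
\def\eop{\hfill$\Box$\bigskip}

\begin{document}
\title{\Large\bf Polynomially subdiffusive fluctuations for the maximal position of
multidimensional branching Brownian motion in random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider branching Brownian motion in $\R^d$, $d\ge2$, whose branching rate is a
finite range function of a Poisson process. Under the velocity condition known from
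dimension one, we prove that the particle cloud at time $t$ lies within distance
$t^{1/2-\varepsilon}$ of $t\W$, where $\W$ is the deterministic limit shape and
$\varepsilon>0$. The same bound holds for the maximal position in every direction and
for the front of the random F-KPP equation. No isotropy of the environment and no
regularity of $\W$ is assumed.
\end{abstract}

\noindent\textbf{AMS 2020 Mathematics Subject Classification:} 60J80; 60K37; 35K57.

\noindent\textbf{Keywords and Phrases:} Branching Brownian motion, F-KPP equation,
shape theorem, fluctuation exponent, Lyapunov norm.

\section{Introduction}

\subsection{Background and assumptions}

In a branching Brownian motion (BBM), each particle diffuses and is replaced at rate one
by two independent copies of itself. On the line, the rightmost position $M_t$ has speed
$\sqrt2$, and Bramson \cite{Br} showed that it trails $\sqrt2t$ by a multiple of $\ln t$.

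A spatially random branching rate changes the size of the second order term. Hou, Ren and
Song \cite{HRS} proved that for one-dimensional BBM in random environment (BBMRE),
$M_t-v^*t$ obeys an annealed invariance principle on the scale $\sqrt t$. \v{C}ern\'y and
Drewitz \cite{CD} had proved this for branching random walk, and Drewitz and Schmitz
\cite{DS} for the F-KPP front. Tightness around an environment-dependent centering was
obtained in \cite{CDO,Kr}. These works use the fact that a path on the line visits every
intermediate point. Kriechbaum \cite{Kr} points to this obstruction and asks what happens
in higher dimensions.

For $d\ge2$ the first order is described by shape and homogenization theorems, see Comets
and Popov \cite{CP} and Lions and Souganidis \cite{LS}. A front can now go around
unfavourable regions, and its fluctuations are expected to have an exponent strictly below
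$1/2$, namely $1/3$ in the plane. The purpose of this paper is to prove that the exponent is
below $1/2$ in every dimension $d\ge2$.

The same question has a long history in first passage percolation. Kesten \cite{Ke} bounded
the variance at distance $n$ by $Cn$, and Alexander \cite{Al} bounded the error in the mean
by $C\sqrt n\ln n$. Benjamini, Kalai and Schramm \cite{BKS} improved the variance to
$Cn/\ln n$. Basu, Sidoravicius and Sly \cite{BSS1,BSS2} reached $Cn^{1-\varepsilon}$ for a
class of planar rotationally invariant models, and Armstrong and Bou-Rabee \cite{AB} have
since obtained further fluctuation bounds for rotationally invariant models. These are the
works closest to ours. In them the limit shape is a Euclidean ball. For the linearization
of our model, Sznitman \cite{Sz1} and Armstrong and Cardaliaguet \cite{AC} proved
concentration at about the scale $\sqrt n$, and Sodin \cite{So} proved the variance bound
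$Cn/\ln n$ on the lattice.

We now describe the model. Let $\omega$ be a homogeneous Poisson process on $\R^d$, possibly
with i.i.d.\ marks, with law $\P$. Let $\theta_x$ be the shift by $-x$, and let
$\xi(x,\omega)=\xi(0,\theta_x\omega)$ be jointly measurable.
\begin{itemize}
\item[{\bf(H1)}] $d\ge2$. There are constants $r_0$ and $0<\ei\le\es<\infty$ such that
$\ei\le\xi\le\es$ for every $\omega$, and $\xi(0,\omega)$ depends only on the restriction
of $\omega$ to the ball $B(0,r_0)$.
\end{itemize}
An example is $\xi(x)=\es\wedge(\ei+\sum_{y\in\omega}\varphi(x-y))$, with any compactly
supported $\varphi\ge0$. Under the quenched law $\mathrm P^\xi_x$ one particle starts at $x$.
Particles move as standard Brownian motions. A particle at $y$ branches at rate $\xi(y)$ and
leaves $k\ge1$ children with probability $p_k$, where $m:=\sum kp_k\in(1,\infty)$. Let
$\mathcal S_t$ be the set of occupied positions at time $t$, and put
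$$M_t(e):=\max_{x\in\mathcal S_t}x\cdot e,\qquad |e|=1.$$

Let $(B_t,\Pi_x)$ be Brownian motion started at $x$, and let $H_y$ be its entrance time in
the closed ball $B(y,1)$. For $\gamma>(m-1)\es$ define the crossing cost and the Lyapunov
norm of Sznitman \cite{Sz2}:
\begin{equation}\label{cost}
a_\gamma(x,y):=-\ln\Pi_x\Big(e^{-\int_0^{H_y}(\gamma-(m-1)\xi(B_s))ds};H_y<\infty\Big),
\qquad \alpha_\gamma(x):=\lim_{n\to\infty}\frac{\E a_\gamma(0,nx)}n .
\end{equation}
Both are concave and nondecreasing in $\gamma$. Comparison with constant rates gives
\begin{equation}\label{const}
\sqrt{2(\gamma-(m-1)\es)}\,|x|\le\alpha_\gamma(x)\le\sqrt{2(\gamma-(m-1)\ei)}\,|x| .
\end{equation}
The limit shape and the directional speed are given by
$$\mu(x):=\sup_{\gamma>(m-1)\es}\frac{\alpha_\gamma(x)}\gamma,\qquad
\W:=\{\mu\le1\},\qquad v^*(e):=\max_{x\in\W}x\cdot e .$$
Our other assumptions are the following.
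\begin{itemize}
\item[{\bf(H2)}] There is $\gamma_0>(m-1)\es$ such that, for every $x$, the supremum
defining $\mu(x)$ is attained at some $\gamma\ge\gamma_0$.
\item[{\bf(H3)}] $\sum k^2p_k<\infty$.
\end{itemize}
For $d=1$, {\bf(H2)} is the condition $\gamma(\lambda^*)>(m-1)\es$ of \cite{HRS}. It holds
whenever $\es<\frac43\ei$: compare the upper bound in \eqref{const} near $\gamma=(m-1)\es$
with the lower bound at $\gamma=2(m-1)\es$.

BBMRE is dual to the F-KPP equation
\begin{equation}\label{KPP}
w_t=\tfrac12\Delta w+\xi(x)F(w),\qquad F(w):=1-w-\sum_kp_k(1-w)^k .
\end{equation}
Solutions are mild solutions with values in $[0,1]$. By McKean's formula,
$\mathrm P^\xi_x(\mathcal S_t\cap B(y,1)\ne\emptyset)$ is the solution with initial value
$1_{B(y,1)}$.

As in \cite{HRS}, we first study a linear problem and then compare it with the particle
system. For the linear problem we show that a bound on $a_\gamma-\alpha_\gamma$ with exponent
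near $1/2$ improves itself by a factor $2$. The plan of feeding a gain of variance back into
a multiscale estimate is also that of \cite{BSS1,BSS2,AB}. We use Alexander's convexity
argument \cite{Al} and the averaging over translations of \cite{BKS}. Curvature of the shape
is replaced by a norm built from $\alpha_\gamma$ at each scale (Lemma \ref{norm}).
Hypercontractivity is replaced by a recursion for Efron--Stein sums, in which only the first
Hoeffding projection has to be estimated (Subsection \ref{s:var}).

The nonlinear problem has a separate difficulty. Trajectories that carry the first moment may
pass through places where the expected population is tiny, and the particles cannot follow
them. We bypass these bottlenecks by reordering fast and slow pieces of nearly optimal
trajectories (Proposition \ref{spread}).

\subsection{Main results}

Write $\|X\|_{\exp}:=\inf\{s>0:\E e^{|X|/s}\le2\}$.

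\begin{thrm}\label{T1}
Assume {\bf(H1)}. For each compact interval $\Gamma\subset((m-1)\es,\infty)$ there are
$\varepsilon,C>0$ such that
$$\|a_\gamma(0,x)-\alpha_\gamma(x)\|_{\exp}\le C(1+|x|)^{1/2-\varepsilon},
\qquad x\in\R^d,\ \gamma\in\Gamma .$$
\end{thrm}

\begin{thrm}\label{T2}
Assume {\bf(H1)}--{\bf(H3)}. There is $\varepsilon>0$ such that the following holds
$\P$-a.s. If $w$ solves \eqref{KPP}, and $w(0,\cdot)$ is compactly supported and not a.e.\
zero, then for all large $t$,
$$w(t,\cdot)\ge1-t^{-1}\ \text{ on }(t-t^{1/2-\varepsilon})\W,\qquad
w(t,\cdot)\le t^{-1}\ \text{ outside }(t+t^{1/2-\varepsilon})\W .$$
\end{thrm}

\begin{thrm}\label{T3}
Assume {\bf(H1)}--{\bf(H3)}, and let $d_H$ be the Hausdorff distance. There are
$\varepsilon,c,C>0$ such that for $t\ge2$,
\begin{equation}\label{haus}
\P\times\mathrm P_0^\xi\Big(\sup_{t\le s\le t+1}d_H(\mathcal S_s,s\W)>t^{1/2-\varepsilon}\Big)
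\le Ce^{-c(\ln t)^2}.
\end{equation}
In particular:

(i) for $\P$-a.e.\ $\omega$, $\mathrm P^\xi_0$-a.s.,
$\sup_{|e|=1}|M_t(e)-v^*(e)t|\le t^{1/2-\varepsilon}$ for all large $t$;

(ii) $\E\times\mathrm E^\xi_0\big(\sup_{|e|=1}|M_t(e)-v^*(e)t|^2\big)\le Ct^{1-2\varepsilon}$
for $t\ge2$.
\end{thrm}

\begin{remark}
Thus the Brownian limit of \cite{HRS} is special to the line. For $d\ge2$, the processes
$(M_{nt}(e)-v^*(e)nt)/\sqrt n$ tend to zero at a polynomial rate. Our $\varepsilon$ is not
explicit, and we do not reach the conjectured exponents.
\end{remark}

\section{Preliminaries}

In this section and in Subsections \ref{s:lin} and \ref{s:var} we assume only {\bf(H1)}. We
fix $\Gamma$, take $\gamma\in\Gamma$, and write $a$, $\alpha$ and $V:=\gamma-(m-1)\xi$.
Constants $c,C$ depend only on $\Gamma$ and the model, and may change from line to line.
In particular $c\le V\le C$.

\subsection{Properties of the crossing cost}

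For an open set $O$, let $a_O\ge a$ be defined as in \eqref{cost} using only paths that stay
in $O$. It depends only on the points of $\omega$ within distance $r_0$ of $O$. Let
$\widehat\Pi_{x,y}$ be the probability measure with density
$\exp\{a(x,y)-\int_0^{H_y}V(B_s)ds\}1_{\{H_y<\infty\}}$ with respect to $\Pi_x$.

\begin{lemma}\label{basic}
The following hold for every $\omega$.

(1) $|a(x,y)-a(x',y')|\le C(1+|x-x'|+|y-y'|)$, $|a(x,y)-a(y,x)|\le C$, and
$$a(x,y)\ge c|x-y|-C,\qquad a(x,z)\le a(x,y)+a(y,z)+C .$$

(2) For a suitable constant $C_1$, the set
$$G(x,y):=\{z:\ a(x,z)+a(z,y)\le a(x,y)+C_1\ln(2+|x-y|)\}$$
contains a continuous curve from $x$ to $y$. If $G(x,y)\subset O$, then
$a_O(x,y)\le a(x,y)+1$.
\end{lemma}
\pf Part (1) is standard, cf.\ \cite[Chapter 5]{Sz2}, and we recall the argument. Let
$|x-x'|\le1$. If $|x-y|\le10$, both $a(x,y)$ and $a(x',y)$ are bounded. Otherwise stop the
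path on leaving $B(x,2)$. The exit laws from $x$ and $x'$, with or without killing at rate
$C$, are comparable to the uniform measure. Hence $|a(x,y)-a(x',y)|\le C$. The strong Markov
property at $H_y$ now gives the triangle inequality, and with it the bound in the second
variable. The lower bound follows from $V\ge c$. Finally, $e^{-a(x,y)}$ is comparable to
$$\int_{B(x,1)}\int_0^\infty\Pi_{x'}\big(e^{-\int_0^tV(B_s)ds};B_t\in B(y,1)\big)\,dt\,dx',$$
which is symmetric in $x,y$ by time reversal.

For (2), the strong Markov property gives
$\widehat\Pi_{x,y}(H_z\le H_y)\le Ce^{a(x,y)-a(x,z)-a(z,y)}$. Sum this over those
$z\in d^{-1}\mathbb Z^d$ for which $B(z,1)\not\subset G(x,y)$. By (1), the sum is at most
$1/2$ if $C_1$ is large. So the path stays in $G(x,y)$ until $H_y$ with probability at least
$1/2$. Also $B(y,1)\subset G(x,y)$ for large $C_1$. Both claims follow. \eop

For a suitable $C\ge1$, the function $A(x):=\E a(0,x)+C$ is therefore subadditive. Hence
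$\alpha$ exists, is a norm, and satisfies $\alpha\le A$. Let $\mathcal P$ be the set of linear
forms $\rho\le\alpha$ such that $\rho(u)=\alpha(u)=1$ for some $u$.

\subsection{A bound with exponent $1/2$}

The next lemma is a form of the argument of \cite{Al}.

\begin{lemma}\label{convex}
Suppose that for each $\rho\in\mathcal P$ there is $y$ with $|y|\le R$ and
$A(y)\le(1+\eta)\rho(y)$. Then for all $x$,
$$A(x)-\alpha(x)\le\eta\,\alpha(x)+\sup_{|z|\le(d+1)R}(A(z)-\alpha(z)).$$
\end{lemma}
\pf By separation, the convex hull of the points $(1+\eta)y/A(y)$, $|y|\le R$, contains
$\{\alpha<1\}$. Let $\eta'>\eta$. By Carath\'eodory's theorem, $x=\sum_{i=0}^dc_iy_i$ with
$c_i\ge0$, $|y_i|\le R$ and $\sum c_iA(y_i)=(1+\eta')\alpha(x)$. Put
$z=\sum(c_i-\lfloor c_i\rfloor)y_i$. Then $A(x)\le\sum\lfloor c_i\rfloor A(y_i)+A(z)$ and
$\alpha(z)\le\sum(c_i-\lfloor c_i\rfloor)A(y_i)$. Add these inequalities and let
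$\eta'\downarrow\eta$. \eop

\begin{lemma}\label{crude}
For $n\ge2$, $|x|\le n$ and $t\ge0$,
$$\P\big(|a(0,x)-\alpha(x)|>C\sqrt{n\ln n}+t\big)\le2e^{-ct^2/n}.$$
\end{lemma}
\pf We use the following inequality \cite[Theorems 6.7 and 6.9]{BLM}. Let $Z$ be a function of
independent variables, and let $Z_i$ be its supremum over the $i$th variable. If
$Z_i-Z\le1$ and $\sum(Z_i-Z)^2\le v$, then $\P(|Z-\E Z|>t)\le2e^{-t^2/(2v+t)}$. For bounded
$Z$ it extends to countably many variables by conditioning on all but finitely many.

Take $Z=a(0,x)$, as a function of the restrictions of $\omega$ to unit cubes. Let $s_i$ be the
$\widehat\Pi_{0,x}$-expected time spent before $H_x$ in the $r_0$-neighbourhood $O_i$ of the
$i$th cube. Jensen's inequality gives $Z_i-Z\le Cs_i$. It also gives
$c\,\widehat\Pi_{0,x}(H_x)\le a(0,x)$, so $\sum s_i\le Cn$. By the strong Markov property and
Lemma \ref{basic}(1),
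$$s_i\le\sup_{z,z'\in\overline O_i}e^{a(z,x)-a(z',x)}\int_0^\infty e^{-ct}dt\le C .$$
Since $0\le Z\le Cn$, we obtain
\begin{equation}\label{conc}
\P(|a(0,x)-\E a(0,x)|>t)\le2e^{-ct^2/n}.
\end{equation}

It remains to bound the mean. For $\rho\in\mathcal P$ let
$\eta(R):=\inf\{A(y)/\rho(y)-1:|y|\le R,\ \rho(y)>0\}$. It is at most $C$ for large $R$ and
decreases to $0$. Let $R$ be large, $R<|y|\le R^2$ and $A(y)\le C\rho(y)$, so that
$|y|\le C\rho(y)$. Starting from $x_0=0$, choose $x_i\in G(x_{i-1},y)$ with $|x_i-x_{i-1}|=R$
until $y$ is within distance $R$, and then set $x_k=y$. Each full step lowers $a(\cdot,y)$ by
at least $cR$. Hence $k\le C|y|/R$, all $x_i$ lie in $B(0,CR^2)$, and
$$a(0,y)\ge\sum_i a(x_{i-1},x_i)-Ck\ln R .$$
By \eqref{conc} and a union bound over a lattice, the following hold together with positive
probability: $a(0,y)\le A(y)+C\sqrt{|y|}$, and $a(z,z')\ge A(z'-z)-C\sqrt{R\ln R}$ for all
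$z,z'\in B(0,CR^2)$ with $|z-z'|\le R$. Therefore
$$A(y)\ge(1+\eta(R))\rho(y)-C|y|\sqrt{\ln R/R}.$$
This shows $\eta(R)\le\eta(R^2)+C\sqrt{\ln R/R}$, and hence $\eta(R)\le C\sqrt{\ln R/R}$.
By Lemma \ref{convex}, $h(n):=\sup_{|x|\le n}(A-\alpha)(x)$ satisfies
$h(n)\le C\sqrt{n\ln n}+h(n/2)$. So $h(n)\le C\sqrt{n\ln n}$. \eop

\subsection{Decomposition into independent slabs}

Fix $\rho\in\mathcal P$ and $u$ with $\rho(u)=\alpha(u)=1$. Put $g:=\alpha-\rho$. Then $g$ is
sublinear, $g(u)=0$ and $g\ge\max(0,-\rho)$. Let $\Lambda$ be any lattice in $\ker\rho$ with
covering radius at most $d$.

Consider thicknesses $L_1,\dots,L_n$ with partial sums $t_j$, and independent environments
$\omega^1,\dots,\omega^n$ with costs $a^j$. Their \emph{patchwork} $\omega$ is the Poisson
process which on the slab $\{t_{j-1}<\rho\le t_j\}$ equals the translate of $\omega^j$ by
$t_{j-1}u$. Here the first and last slabs are extended to infinity. A \emph{chain} is a
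sequence $z_0,\dots,z_n\in\Lambda$ with $z_0=z_n=0$. Define
$$a^{\rm dir}:=\min_{\text{chains}}\sum_{j=1}^na^j(z_{j-1},L_ju+z_j).$$
Let $\mathcal H_N$ be the event that each of $\omega,\omega^1,\dots,\omega^n$ satisfies
$$|a(x,y)-\alpha(y-x)|\le N^{0.05}(1+|x-y|)^{1/2}\qquad\text{for all }x,y\in B(0,N^2).$$

\begin{lemma}\label{slab}
Fix $k$. Let $n\le k$, $N/k\le L_j\le kN$ and $N\ge N_0(k)$. Then
$\P(\mathcal H_N^c)\le e^{-N^{0.09}}$. On $\mathcal H_N$ we have
$|a(0,t_nu)-a^{\rm dir}|\le N^{0.4}$, and every step of a minimizing chain satisfies
$g(L_ju+z_j-z_{j-1})\le N^{0.6}$. Moreover $\|a(0,t_nu)-a^{\rm dir}\|_2\le2N^{0.4}$.
\end{lemma}
\pf The probability bound follows from Lemmas \ref{basic}(1) and \ref{crude}. Work on
$\mathcal H_N$. All points below have norm $O(N)$, so
\begin{equation}\label{legs}
g(x'-x)+g(y-x')\le g(y-x)+O(N^{0.55})\qquad\text{for }x'\in G(x,y).
\end{equation}

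Let $a,a'$ be the costs of $\omega$ and of the translate of $\omega^j$, in either order. We
claim that
\begin{equation}\label{loc}
a'(x,y)\le a(x,y)+O(N^{0.375})\quad\text{if }\rho(x)=t_{j-1},\ \rho(y)=t_j,\ g(y-x)\le N^{0.6}.
\end{equation}
Put $r=N^{0.65}$. Choose $x'\in G(x,y)$ with $\rho(x')=t_{j-1}+r$, and $y'\in G(x',y)$ with
$\rho(y')=t_j-r$. Then
$$a(x,x')+a(x',y')+a(y',y)\le a(x,y)+O(\ln N).$$
By \eqref{legs}, the three pieces have $g\le2N^{0.6}$. So the two outer pieces have length
$O(r)$, and on them $a$ and $a'$ differ by $O(N^{0.375})$. By \eqref{legs} and $g\ge-\rho$,
the set $G(x',y')$ lies in $\{t_{j-1}+r/2<\rho<t_j-r/2\}$, where the two potentials agree.
Hence $a'(x',y')\le a(x',y')+1$. The triangle inequality gives \eqref{loc}.

Comparison with the chain $z_j\equiv0$ shows that along a minimizing chain the values of $g$
sum to $O(N^{0.55})$. Thus \eqref{loc} gives $a(0,t_nu)\le a^{\rm dir}+O(N^{0.375})$.
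Conversely, choose successively $x_j\in G(x_{j-1},t_nu)$ with $\rho(x_j)=t_j$, where $x_0=0$
and $x_n=t_nu$. Then $\sum a(x_{j-1},x_j)\le a(0,t_nu)+O(\ln N)$, and \eqref{loc} applies to
each step by \eqref{legs}. Rounding to $\Lambda$ costs $O(1)$. The $L^2$ bound follows because
both costs are always $O(N)$. \eop

\subsection{Estimates adapted to the Lyapunov norm}

Let $0<\varepsilon\le0.01$. Call $Q:[1,\infty)\to[1,\infty)$ an \emph{$\varepsilon$-bound} for
$\gamma$ if, for all $n,R\ge1$,
$$R^{1/2-\varepsilon}\le\frac{Q(Rn)}{Q(n)}\le R^{0.51},\qquad
\sup_{|x|\le n}\|a(0,x)-\alpha(x)\|_{\exp}\le Q(n).$$
In this subsection $Q$ is an $\varepsilon$-bound, $L$ is large, and $q_L$ is a number with
$Q(L)/2\le q_L\le L$. Constants do not depend on $\varepsilon,Q,L,q_L,\rho$ or $u$.

\begin{lemma}\label{norm}
There are a Hilbert norm $\|\cdot\|$ and a linear form $\ell$ on $\ker\rho$, with
$|\ell(z)|\le\|z\|$ and $c|z|/L\le\|z\|\le C|z|/q_L$, such that
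$$\psi(s,z):=g(sLu+z)/q_L-\ell(z)$$
is sublinear on $\R\times\ker\rho$, is nonincreasing in $s$, and satisfies
\begin{equation}\label{psi}
\psi(s,z)\ge\frac{\|z\|}{2d}-s_+,\qquad\psi(s,z)\le2s\quad\text{if }\|z\|\le s .
\end{equation}
\end{lemma}
\pf The function $\phi(z)=g(Lu+z)/q_L$ is convex and nonnegative. It is at most $C|z|/q_L$ and
grows linearly at infinity. So the linear forms $p\le\phi+1$ make up a convex body $P$, which
contains $0$ and on which $|p|\le C/q_L$. By John's theorem, there are $\ell$ and a centred
ellipsoid $\mathcal E$ with $\ell+\mathcal E\subset P\subset\ell+d\,\mathcal E$. Define
$\|z\|:=2d\max_{p\in\mathcal E}p(z)$. The first inclusion gives
$\phi-\ell\ge\|\cdot\|/(2d)-1$ and $\|z\|\le C|z|/q_L$. Since $0\in P$, the second gives
$|p(z)|\le\|z\|$ for all $p\in P$, and in particular for $p=\ell$.

Suppose $\phi(z)>1$. Choose $t\in(0,1)$ with $\phi(tz)=1$, and a subgradient $p$ at $tz$.
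Then $p(tz)\ge1$ and $p\le\phi+p(tz)-1$. Hence $p/p(tz)\in P$, which gives $\|z\|\ge1/t>1$.
Thus $\|z\|\le1$ implies $\phi(z)\le1$, and so $\alpha(Lu+z)\le2L$ and $|z|\le CL$. This
proves \eqref{psi} for $s=1$. The general case follows from homogeneity and from
monotonicity in $s$, which holds because $g(u)=0$. \eop

We identify $X=(s,z)$ with the point $sLu+z$ and put $\|X\|:=|s|+\|z\|$. For $X'=(s',z')$ let
$$\hat a(X,X'):=\frac{a(X,X')-(s'-s)L}{q_L}-\ell(z'-z).$$
Then $\hat a(X,X')-\psi(X'-X)=(a(X,X')-\alpha(X'-X))/q_L$. For $i\ge0$ fix a maximal
$2^{-i}/100$-separated set for $\|\cdot\|$. Let $\pi_i(X)$ be a point of this set nearest to
$X$, and put $X_i^\pm:=\pi_i(X)\pm(2^{-i}/10,0)$.

\begin{lemma}\label{net}
There is a random variable $\zeta\ge0$ with $\|\zeta\|_{\exp}\le C$ such that the following
hold.

(1) For all $X$ and $0\le i\le\log_2L$,
$$\hat a(X_i^-,X)\vee\hat a(X,X_i^+)\le2^{-i/3}\big(\zeta+C\ln(2+\|X\|)\big)+C\ln L/q_L .$$

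(2) If $\alpha(X'-X)\le4L$, then with $\zeta'=\zeta+C\ln(2+\|X\|+\|X'\|)$,
$$\psi(X'-X+(\tfrac12,0))-\zeta'\le\hat a(X,X')\le\psi(X'-X-(\tfrac12,0))+\zeta' .$$
\end{lemma}
\pf Call $(Z,Z')$ a pair of level $i\le\log_2L$ if both points are of the form $X_i^\pm$ or
$X_{i+1}^\pm$, for some points $X$, and their Euclidean distance is at most $C2^{-i}L$. For
such a pair,
$$\|\hat a(Z,Z')-\psi(Z'-Z)\|_{\exp}\le Q(C2^{-i}L)/q_L\le C2^{-0.49i}.$$
For $R\ge1$, at most $(C2^iR)^{2d}$ such pairs have $\|Z\|+\|Z'\|\le R$. A union bound
therefore gives $\zeta_0\ge0$ with $\|\zeta_0\|_{\exp}\le C$ such that, at all levels,
\begin{equation}\label{pairs}
|\hat a(Z,Z')-\psi(Z'-Z)|\le2^{-0.49i}\big(\zeta_0+Ci+C\ln(2+\|Z\|+\|Z'\|)\big).
\end{equation}
The vectors $X_{i+1}^--X_i^-$ and $X_i^+-X_{i+1}^+$ have the form $(s,z)$ with
$\|z\|\le s\le2^{-i-1}$. So $\psi\le2^{-i}$ on them. Sum \eqref{pairs} over the levels from
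$i$ to $\log_2L$, where the points are within Euclidean distance $C$ of $X$. This gives (1),
with $\zeta$ a multiple of $\zeta_0$.

For the upper bound in (2), go from $X$ to $X'$ through $X_0^+$ and $X_0'^-$. For the lower
bound, go from $X_0^-$ to $X_0'^+$ through $X$ and $X'$. In both cases use (1), the bound
\eqref{pairs} at level $0$, and the sublinearity of $\psi$. The leftover vectors lie within
$0.02$ of $(0.3,0)$, so $\psi\le1$ on them. Enlarging $\zeta$ by a constant factor completes
the proof. \eop

In the setting of Lemma \ref{slab}, suppose that $L_j=\sigma_jL$ with $1\le\sigma_j<2$. Let
$\zeta_j$ be the variable $\zeta$ of $\omega^j$, and write
$\hat a^j(z,z'):=\hat a^j((0,z),(\sigma_j,z'))$. The terms in $\ell$ cancel along a chain, so
$(a^{\rm dir}-t_n)/q_L=\min\sum_j\hat a^j(z_{j-1},z_j)$.

\begin{lemma}\label{chain}
On $\mathcal H_N$, a minimizing chain satisfies
$$\sum_j\|z_j-z_{j-1}\|+\frac{|a^{\rm dir}-t_n|}{q_L}\le C\sum_j\zeta_j+Cn\ln(2+n).$$
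\end{lemma}
\pf Let $S=\sum\|z_j-z_{j-1}\|$. By Lemma \ref{slab}, Lemma \ref{net}(2) applies to every
step. It also applies to the chain $z_j\equiv0$. With \eqref{psi} this gives
$$\frac S{2d}-\sum_j\big(\zeta_j+C\ln(2+S)\big)\le\frac{a^{\rm dir}-t_n}{q_L}
\le\sum_j(\zeta_j+C).$$
Now use $Cn\ln(2+S)\le S/(4d)+C'n\ln(2+n)$. \eop

\section{Proof of the main results}

\subsection{Proof of Theorem \ref{T1}}\label{s:lin}

A \emph{test sequence} is a sequence of quadruples $(\varepsilon,\gamma,Q,N)$ such that
$\varepsilon\to0$, $N\to\infty$, $\gamma\in\Gamma$, $Q$ is an $\varepsilon$-bound for
$\gamma$, and $q:=Q(N)=O(N^{0.51})$. We suppress the index. Limits and the word
``eventually'' refer to this sequence, and $(\rho,u)$ may vary along it.

Note that $q\ge N^{0.49}$. If $N$ is replaced by $N'$ with $N'/N$ bounded away from $0$ and
$\infty$, we again have a test sequence, and $Q(N')$ is comparable to $q$. Since
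$\varepsilon\to0$, for each fixed $s\in(0,1]$ we have
\begin{equation}\label{scale}
Q(sN)\le2\sqrt s\,q\qquad\text{eventually}.
\end{equation}
For $L=sN$ we may therefore take $q_L:=\sqrt s\,q$ in the preceding lemmas.

The main step is the following lemma. Its proof is given in Subsection \ref{s:var}.

\begin{lemma}\label{var}
For every $\eta>0$, eventually there is $s\in[1,1+\eta]$ with $\Var a(0,sNu)\le\eta q^2$.
\end{lemma}

\begin{lemma}\label{good}
For every $\delta>0$, eventually, for each $\rho\in\mathcal P$ there is $y$ with $|y|\le CN$,
$\rho(y)\ge N$ and $A(y)\le\rho(y)+\delta q$.
\end{lemma}
\pf It suffices to treat an arbitrary sequence of forms $\rho$. Take $k$ slabs of thickness
$L=N$. Eventually, with probability at least $1/2$, the event $\mathcal H_N$ occurs,
$\sum\zeta_j\le Ck$, and $a^{\rm dir}-kN\le Ck^{0.51}q$. Fix $k$ so large that some step
$(X,X')$ of a minimizing chain then has $a^j(X,X')\le N+\delta q/4$. By Lemma \ref{chain},
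$\|X\|$ and $\|X'\|$ are bounded in terms of $k$. By Lemma \ref{net}(1) we can fix
$i=i(\delta)$ such that
$$a^j(X_i^-,X_i'^+)\le\rho(X_i'^+-X_i^-)+\delta q/2 .$$
The number of possible triples $(j,X_i^-,X_i'^+)$ is bounded in terms of $\delta$. By
stationarity, there are $p=p(\delta)>0$ and a deterministic $y$ with $N\le\rho(y)\le2N$ and
$$\P\big(a(0,y)\le\rho(y)+\delta q/2\big)\ge p .$$
This forces $|y|\le CN$. Since $Q$ is an $\varepsilon$-bound, it also forces
$g(y)\le C(\delta)q$.

Apply Lemma \ref{var} with $\alpha(y)$ and $y/\alpha(y)$ in place of $N$ and $u$. It gives
$s\in[1,1+\eta]$ with $\Var a(0,sy)\le C\eta q^2$. By \eqref{scale},
$$\|a(y,sy)-\rho(sy-y)\|_2\le C\sqrt\eta\,q+\eta\,g(y).$$
If $\eta$ is small in terms of $\delta$, the triangle inequality gives
$\P(a(0,sy)\le\rho(sy)+3\delta q/4)\ge p/2$. For small enough $\eta$, Chebyshev's inequality
then gives $A(sy)\le\rho(sy)+\delta q$. \eop

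\begin{lemma}\label{zero}
Along every test sequence, $\|a(0,Nu)-N\|_{\exp}/q\to0$.
\end{lemma}
\pf Let $\chi=(a(0,Nu)-N)/q$. With $s$ from Lemma \ref{var}, use
$$a(0,Nu)\ge a(0,sNu)-a(Nu,sNu)-C,\qquad \E a(0,sNu)\ge sN-C .$$
Together with \eqref{scale}, these give $\limsup\E\chi_-\le C\sqrt\eta$. So $\E\chi_-\to0$.

Next apply Lemma \ref{good} with $N/k$ in place of $N$ and $\delta=k^{-2}$. The hypothesis of
Lemma \ref{convex} then holds with $R=CN/k$ and $\eta=q/(kN)$. Therefore, eventually,
$$A(Nu)-N\le q/k+CQ(CN/k)\le Cq/\sqrt k .$$
Since $k$ is arbitrary, $\limsup\E\chi\le0$. Hence $\E|\chi|\to0$.

It remains to show that $\limsup\E e^{\lambda|\chi|}<\infty$ for every $\lambda$. Uniform
integrability then gives $\E e^{\lambda|\chi|}\to1$ for every $\lambda$, as required. Take $k$
slabs of thickness $N/k$. By Lemmas \ref{slab} and \ref{chain},
$$|\chi|\le Ck^{-1/2}\sum_{j\le k}\zeta_j+C(k)\qquad\text{on }\mathcal H_N .$$
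The $\zeta_j$ are independent, so $\E(e^{\lambda|\chi|};\mathcal H_N)$ is bounded if
$k\ge C\lambda^2$. By Lemma \ref{crude} and $q\ge N^{0.49}$, eventually
$\E e^{2\lambda|\chi|}\le e^{N^{0.03}}$. The Cauchy--Schwarz inequality then gives
$\E(e^{\lambda|\chi|};\mathcal H_N^c)\to0$. \eop

\noindent\textbf{Proof of Theorem \ref{T1}:} We claim that there are $\varepsilon$ and $n_0$
such that every $\varepsilon$-bound $Q$, for any $\gamma\in\Gamma$, satisfies
\begin{equation}\label{half}
\|a(0,x)-\alpha(x)\|_{\exp}\le Q(|x|)/2\qquad\text{for }|x|\ge n_0 .
\end{equation}
Otherwise there are counterexamples with $\varepsilon\to0$ and $|x|\to\infty$. By Lemma
\ref{crude} they eventually satisfy $Q(|x|)\le|x|^{0.51}$. With $N=\alpha(x)$ and $u=x/N$ they
form a test sequence, which contradicts Lemma \ref{zero}.

Choose $K_0\ge1$ that bounds the left side of \eqref{half} for $|x|\le n_0$, and put
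$$Q_\theta(n):=\max(K_0n^{1/2-\varepsilon},\theta n^{0.51}).$$
By Lemma \ref{crude}, $Q_\theta$ is an $\varepsilon$-bound for large $\theta$. By
\eqref{half}, if $Q_\theta$ is one, then so is $Q_{\theta/2}$. Let $\theta\to0$. \eop

\subsection{Proof of Theorem \ref{T2}}

In this subsection and the next we assume {\bf(H1)}--{\bf(H3)}. By {\bf(H2)} and \eqref{const},
we can choose $\Gamma=[\gamma_1,\gamma_2]\subset((m-1)\es,\infty)$ and $\delta_0>0$ such that
each $\mu(x)$ is attained at some $\gamma^*\in[\gamma_1+\delta_0,\gamma_2-\delta_0]$. Let
$\beta\in(0,1/2)$ be the exponent in Theorem \ref{T1}, and put $E_n:=n^\beta(\ln n)^3$. Define
$$\Omega_n:=\{|a_\gamma(x,y)-\alpha_\gamma(y-x)|\le E_n\text{ for all }\gamma\in\Gamma,\
x,y\in B(0,n\ln n)\}.$$
Then $\P(\Omega_n^c)\le Ce^{-c(\ln n)^2}$. To see this, apply Theorem \ref{T1} on a lattice of
points and a grid of values of $\gamma$ with mesh $n^{-2}$. Then use that $a_\gamma$ is
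monotone in $\gamma$, and that $\gamma\mapsto\alpha_\gamma(z)$ is $C|z|$-Lipschitz on $\Gamma$
by concavity. From now on $n$ is large and $\omega\in\Omega_n$.

For $p=(s,z)\in\R\times\R^d$ and a fixed $\gamma^*\in[\gamma_1+\delta_0,\gamma_2-\delta_0]$,
put
$$f(p):=\min_{\gamma\in\Gamma}(\gamma s-\alpha_\gamma(z)),\qquad
\Theta(p):=\gamma^*s-\alpha_{\gamma^*}(z)-f(p)\ge0 .$$
The function $f$ is Lipschitz, positively homogeneous, superadditive and even in $z$. It
satisfies $f(p)+f(-p)\le-c|p|$. Let
$$U(s;x,y):=\Pi_x\big(e^{\int_0^s(m-1)\xi(B_r)dr};B_s\in B(y,1)\big),\qquad
U_*(s;x,y):=\inf_{x'\in B(x,1)}U(s;x',y).$$
By the Markov property, $U_*(s+s';x,y')\ge U_*(s;x,y)U_*(s';y,y')$. Since $V\ge0$, we have
$U(s;x,y)\le e^{\gamma s-a_\gamma(x,y)}$ for all $\gamma\in\Gamma$. Hence
\begin{equation}\label{Uup}
\ln U(s;x,y)\le f(s,y-x)+E_n,\qquad x,y\in B(0,n\ln n).
\end{equation}

\begin{lemma}\label{Ulow}
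Let $|x|\le2n$ and $p=(s,z)$ with $|p|\le n$. There is $\tilde s\in[0,Cn]$ such that
$$|\tilde s-s|\le C(\Theta(p)+E_n\ln n),\qquad
\ln U_*(\tilde s;x,x+z)\ge f(p)-C(\Theta(p)+E_n\ln n).$$
\end{lemma}
\pf Put $y=x+z/2$ and $h(r)=\ln U_*(r;x,y)$. The strong Markov property at $H_y$ gives
$$\sum_{r\in\mathbb N}e^{-\gamma r}U(r;x',y)\ge ce^{-a_\gamma(x,y)},\qquad x'\in B(x,1).$$
The $r$th term is at most $e^{-cr}$, so the terms with $r>C(1+|z|)$ can be dropped. Also
$U_*(r+1;x,y)\ge c\int_{B(x,1)}U(r;x',y)dx'$. Thus, with $r$ ranging over the integers in
$[1,C(1+|z|)]$,
$$\min_{\gamma\in\Gamma}\max_r\{h(r)+\gamma(s/2-r)\}\ge f(p/2)-2E_n .$$
Apply the minimax theorem to the convex hull of the points $(r,h(r))$. The maximum is attained
on the upper boundary of this polygon. So there are $r,r'$ and $\lambda\in[1/2,1]$ such that,
with $\bar r=\lambda r+(1-\lambda)r'$,
$$\lambda h(r)+(1-\lambda)h(r')+f(s/2-\bar r,0)\ge f(p/2)-2E_n .$$
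We have
$$(s-r,z/2)=(2\lambda-1)(r,z/2)+2(1-\lambda)(r',z/2)+2(s/2-\bar r,0).$$
Superadditivity and \eqref{Uup} therefore give
$$h(r)+f(s-r,z/2)\ge f(p)-5E_n .$$

This argument is valid for every real $s$. Repeat it from $y$ with the vector $(s-r,z/2)$, and
so on. After $O(\ln n)$ rounds the remaining displacement is at most $1$, and we cover it in
unit time. Let $\tilde s\le Cn$ be the total time used. Then
$$\ln U_*(\tilde s;x,x+z)+f(s-\tilde s,0)\ge f(p)-CE_n\ln n .$$
The first term is at most $\gamma^*\tilde s-\alpha_{\gamma^*}(z)+E_n$. The second is at most
$\gamma^*(s-\tilde s)-\delta_0|s-\tilde s|$. Hence
$\delta_0|s-\tilde s|\le\Theta(p)+CE_n\ln n$, and both claims follow. \eop

Say that a solution $w$ of \eqref{KPP} \emph{has depth $y$ at} $(t,x)$ if
$w(t,\cdot)\ge e^{-y}$ on $B(x,1)$. It then also has every larger depth.

\begin{lemma}\label{step}
There is $C_2\ge1$ with the following property. Let $|x|\le n$, let $p=(s,z)$ with $|p|\le n$,
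and let $R\ge C_2(\Theta(p)+E_n\ln n)$. Suppose that $w$ has depth $y$ at $(t,x)$, where
\begin{equation}\label{reserve}
y\ge R+\max\{f(p'):\ f(p')+f(p-p')\ge f(p)-R\}.
\end{equation}
Then $w$ has depth $y-f(p)+R$ at $(t+\tilde s,x+z)$, for some $\tilde s\ge0$ with
$|\tilde s-s|\le R$.
\end{lemma}
\pf Write $R'=\Theta(p)+E_n\ln n$ and $v(r,\cdot)=e^{-y}U(r;\cdot,x)$. By Lemma \ref{Ulow},
applied from $x+z$ to $x$, there is $\tilde s\in[0,Cn]$ with $|\tilde s-s|\le CR'$ and
\begin{equation}\label{main}
v(\tilde s,x_1)\ge e^{f(p)-y-CR'},\qquad x_1\in B(x+z,1).
\end{equation}
Let $\underline w$ solve \eqref{KPP} with initial value $e^{-y}1_{B(x,1)}$. Then
$\underline w\le w(t+\cdot,\cdot)$ and $\underline w\le v$. By {\bf(H3)},
$F(\underline w)/\underline w\ge(m-1-C\underline w)_+$. Therefore
$$\xi F(\underline w)/\underline w\ge(m-1)\xi-Cn^{-2}-C1_{\{v>n^{-2}\}} .$$
Insert this in the Feynman--Kac formula for $\underline w$, and use $e^{-\lambda}\ge1-\lambda$
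and the Markov property. We get
$$e^{C/n}\underline w(\tilde s,x_1)\ge v(\tilde s,x_1)-C\int_0^{\tilde s}
\Pi_{x_1}\Big(e^{\int_0^{\tilde s-r}(m-1)\xi(B_{r'})dr'}
(v1_{\{v>n^{-2}\}})(r,B_{\tilde s-r})\Big)dr .$$

Split the expectation according to the ball $B(x',1)$, $x'\in d^{-1}\mathbb Z^d$, that contains
$B_{\tilde s-r}$. The points with $|x'|>\frac12n\ln n$ contribute at most
$e^{-y+Cn-cn\ln n}$. For any other point put $p'=(r,x'-x)$. By \eqref{Uup}, its contribution is
at most
$$e^{f(p')+f(p-p')-y+CR'},$$
and it vanishes unless $f(p')\ge y-2E_n>y-R$. In that case \eqref{reserve} gives
$f(p')+f(p-p')<f(p)-R$. So the subtracted term is at most
$n^Ce^{f(p)-y-R+CR'}+e^{-y-cn\ln n}$. For large $C_2$ this is less than half the right side of
\eqref{main}, and the lemma follows. \eop

\begin{prop}\label{spread}
There is $c_1>0$ with the following property. If $|x_0|,|x|\le c_1n$ and $w$ has depth $E_n$
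at $(0,x_0)$, then
$$w(t,x_0+x)\ge1-e^{-E_n}\qquad\text{for all }t\ge\mu(x)+CE_n(\ln n)^2 .$$
\end{prop}
\pf Let $P=(\mu(x),x)$ and let $\gamma^*$ attain $\mu(x)$. Then $f(P)=\Theta(P)=0$. Put
$$k=\lceil4C_2\rceil,\qquad R=2C_2E_n\ln n,\qquad J=\lceil\ln n\rceil,\qquad
P_j=(k-1)k^{-j}P\quad(j\ge1).$$
Let $p_j$ maximize $f$ on the compact set $\{p:f(p)+f(P_j-p)\ge-2R\}$, which contains $0$.
Write $h_j=f(p_j)\ge0$ and $\bar p_j=P_j-p_j$. Then
$$-h_j-2R\le f(\bar p_j)\le-h_j,\qquad\Theta(p_j)+\Theta(\bar p_j)\le2R,\qquad
|p_j|+|\bar p_j|\le C(|P_j|+R).$$
The second bound uses the triangle inequality for $\alpha_{\gamma^*}$, and the third uses
$f(p)+f(-p)\le-c|p|$. In particular $h_{J+1}\le CR$.

Let $p$ be $p_j/k$ or $\bar p_j/k$. Then $\Theta(p)\le2R/k$, so
$R\ge C_2(\Theta(p)+E_n\ln n)$. If $f(p')+f(p-p')\ge f(p)-R$, superadditivity gives
$$f(p')+f(P_{j+1}-p')\ge f(p)+f(P_{j+1}-p)-R\ge-2R/k-R\ge-2R ,$$
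and hence $f(p')\le h_{j+1}$. So \eqref{reserve} holds for such a step whenever
$y\ge R+h_{j+1}$.

Start with the depth $y_0=R+h_{J+1}$ and apply Lemma \ref{step} repeatedly, replacing $y$ by
$y-f(p)+R$ each time. In a first phase, make $k$ steps $\bar p_j/k$ for $j=J,J-1,\dots,1$. In a
second phase, make $k$ steps $p_j/k$ for $j=1,\dots,J$. The $k$ steps of index $j$ raise the
depth by at least $h_j$ in the first phase, and lower it by at most $h_j$ in the second. So
before each step of index $j$ the depth is at least $y_0+\sum_{j<i\le J}h_i$, which is at least
$R+h_{j+1}$. All positions and steps have norm at most $n$ if $c_1$ is small. Thus every step
is allowed.

The steps add up to $(1-k^{-J})P$. We conclude that $w$ has depth
$y_0+(2k+2)JR\le CE_n(\ln n)^2$ at some $(t_1,x_1)$ with
$$t_1\le\mu(x)+CE_n(\ln n)^2,\qquad |x_1-x_0-x|\le1 .$$
Lemma \ref{hom} in the Appendix completes the proof. \eop

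\noindent\textbf{Proof of Theorem \ref{T2}:} Take $0<\varepsilon<1/2-\beta$. Almost surely,
$\Omega_n$ occurs for all large $n$. Let $n=\lceil Ct\rceil$, with $C$ so large that
$2t\W\subset B(0,c_1n)$. Comparison with the heat equation shows that $w$ has finite depth at
$(1,0)$. So Proposition \ref{spread} gives the first bound.

For the second, cover the support of $w(0,\cdot)$ by finitely many unit balls and use
$F(w)\le(m-1)w$. This gives $w(t,x)\le C(w)e^{\gamma t-a_\gamma(x,0)}$ for $\gamma\in\Gamma$.
If $|x|\le n\ln n$, choose $\gamma$ attaining $\mu(x)$. The exponent is then at most
$\gamma(t-\mu(x))+E_n$. If $|x|>n\ln n$, use $a_\gamma(x,0)\ge c|x|-C$. \eop

\subsection{Proof of Theorem \ref{T3}}

Take $\varepsilon$ and $n$ as in the last proof, let $t$ be large and $\omega\in\Omega_n$, and
put $r=E_n(\ln n)^3$. Apply the many-to-one formula to particles stopped on entering $B(y,1)$.
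The probability that some particle enters this ball by time $t+1$ is at most
$$\Pi_0\big(e^{\int_0^{H_y}(m-1)\xi(B_s)ds};H_y\le t+1\big)\le e^{\gamma(t+1)-a_\gamma(0,y)} .$$
If $\mu(y)=t+r$ and $\gamma$ attains $\mu(y)$, this is at most $e^{-E_n}$. The boundary of
$(t+r)\W$ is covered by $O(t^d)$ such balls. So, except with probability $Ct^de^{-E_n}$, all
particles stay in $(t+r)\W$ until time $t+1$.

Conversely, let $y\in(t-r)\W$. By McKean's formula and Proposition \ref{spread}, with $x_0=y$
and $x=-y$, the ball $B(y,1)$ is occupied at time $t$ with probability at least $1-e^{-E_n}$.
Choose a particle in it and follow its first child at each branching. This line of descent
moves by more than $\ln t$ during $[t,t+1]$ with probability at most $Ce^{-c(\ln t)^2}$. Take a
union bound over a $1$-net of $(t-r)\W$, and add $\P(\Omega_n^c)$. Since
$r=o(t^{1/2-\varepsilon})$, this proves \eqref{haus}.

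We have $|M_t(e)-v^*(e)t|\le d_H(\mathcal S_t,t\W)$. So (i) follows from the Borel--Cantelli
lemma and Fubini's theorem. The many-to-one formula gives
$\mathrm P_0^\xi(\max_{x\in\mathcal S_t}|x|>\lambda)\le e^{Ct}\Pi_0(|B_t|>\lambda)$. Hence
$d_H(\mathcal S_t,t\W)$ has fourth moment at most $Ct^4$, and (ii) follows from \eqref{haus}
and the Cauchy--Schwarz inequality. \eop

\subsection{Proof of Lemma \ref{var}}\label{s:var}

Fix a large integer $M$. All estimates below hold eventually along the test sequence, and the
constants $C$ do not depend on $M$. Put
$$\tau=(\ln M)^2,\qquad b=\lceil e^{\sqrt{\ln M}}\rceil,\qquad K=b^{11},\qquad
i_*=\Big\lfloor\frac{\ln M}{2\ln K}\Big\rfloor .$$
Then $K^{i_*}\le\sqrt M$. As $M\to\infty$, both $b$ and $2^{i_*}$ grow faster than any power of
$\tau$.

A \emph{base slab} has thickness $L_0=N/M$. For $n\le20M$ independent base slabs let
$$Z_n:=(a^{\rm dir}-nL_0)/q_{L_0},\qquad q_{L_0}=q/\sqrt M,$$
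and let $Z_0=0$. By Lemma \ref{slab} and \eqref{scale}, $\E Z_n^2\le Cn$. We shall prove that
\begin{equation}\label{goal}
\sum_{n=M}^{2M}\Var Z_n\le CM^2\big(\tau2^{-i_*}+\tau^3b^{-1/4}+\tau M^{-1/2}\big).
\end{equation}
This implies the lemma. Indeed, for large $M$, some $n\in[M,(1+\eta)M]$ then has
$\Var Z_n\le\eta M/4$. Lemma \ref{slab} gives
$\Var a(0,nL_0u)\le\eta q^2/2+8N^{0.8}\le\eta q^2$.

\medskip\noindent{\bf Step 1} (Deleting slabs). Take $t+s+t'$ base slabs. Let $D(t,s,t')$ be
$Z_{t+s+t'}$ minus the corresponding quantity for the sequence with the middle $s$ slabs
deleted. We claim that for $1\le s\le M$,
\begin{equation}\label{drop}
\max_{t\le4M}\sum_{t'\le4M}\E D(t,s,t')^2+\max_{t'\le4M}\sum_{t\le4M}\E D(t,s,t')^2
\le CsM\tau .
\end{equation}

A minimizing chain of the shortened sequence passes the cut at a point $z$ that is independent
of the deleted slabs. Extend it through those slabs from $z$ to $z$. This bounds $D$ above by a
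variable with the law of $Z_s$. So $\E D_+^2\le Cs$ whenever $t+s+t'\le20M$.

Fix $t$. Let $y_j$ be the value of $Z$ for $t$ given slabs followed by the last $j$ terms of an
independent left-infinite sequence of slabs. Then $D(t,s,t')$ has the law of
$y_{t'+s}-y_{t'}$. Fix $0\le r<s$, and an integer $p$ with $5M\le s2^p\le10M$. Cut
$[r,r+s2^p]$ into intervals of length $s2^l$. Let $\Sigma_l$ be the sum, over these intervals,
of the second moments of the negative parts of the increments of $y$. For real $x,x'$,
$$x_-^2+x_-'^2\le(1+1/p)(x+x')_-^2+(1+p)(x_+^2+x_+'^2).$$
Hence $\Sigma_l\le(1+1/p)\Sigma_{l+1}+CpM$. Since $\Sigma_p\le CM$, we get
$\Sigma_0\le Cp^2M\le CM\tau$. Summing over $r$ bounds the first term of \eqref{drop}. The
second is treated in the same way, with the two ends exchanged.

\medskip\noindent{\bf Step 2} (A recursion). Let $M\le n\le2M$ and $0\le i\le i_*$. The
\emph{intervals of level $i$} are $(jK^i,(j+1)K^i]$ for $0\le j\le\lfloor n/K^i\rfloor-2$.
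The rest of $(0,n]$ is the \emph{remainder}. Its length is in $[K^i,2K^i)$. Each interval of
level $i+1$ is a union of $K$ intervals of level $i$. Let $\Var_I$ denote the variance given
all slabs outside $I$, and put
$$\mathcal V_i:=\sum_{n=M}^{2M}\ \sum_{I\text{ of level }i}\E\Var_IZ_n .$$

Deleting a slab produces a variable independent of that slab. So \eqref{drop} gives
$\mathcal V_0\le CM^2\tau$. Now apply the Efron--Stein inequality to the intervals of level
$i_*$ and the individual base slabs of the remainder. The latter have $t'<2\sqrt M$, so by
\eqref{drop},
$$\sum_n\Var Z_n\le\mathcal V_{i_*}+CM^{3/2}\tau .$$

For a function $Z$ of independent variables $(X_J)$,
$$2\Var Z\le\sum_J\E\Var_JZ+\sum_J\Var\E(Z|X_J).$$
Indeed, a Hoeffding component of order $k$ is counted $k$ times in the first sum, and the
second sum counts the components of order one. For an interval $I$ of level $i+1$, let $\G$ be
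the $\sigma$-field of the slabs outside $I$. Define
$$\mathcal L_I(Z):=\sum_{J\subset I}\Var\big(\E(Z\,|\,\G,\text{slabs in }J)\,\big|\,\G\big),$$
where $J$ runs over the $K$ intervals of level $i$ in $I$. Note that $\E\mathcal L_I(Z)$ is the
squared norm of an orthogonal projection of $Z$. For variables $X$ indexed by the pairs
$(n,I)$, write
$$\langle X\rangle:=K^{i+1}M^{-2}\sum_{n,I}\E X,\qquad\text{so that }\langle1\rangle\le C .$$
Applying the inequality above given $\G$, we get
$$2\mathcal V_{i+1}\le\mathcal V_i+M^2K^{-1}\langle\mathcal L_I(K^{-i/2}Z_n)\rangle .$$
Thus \eqref{goal} follows once we prove, for each $i<i_*$, that
\begin{equation}\label{one}
\langle\mathcal L_I(K^{-i/2}Z_n)\rangle\le CK\tau^3b^{-1/4}.
\end{equation}

\medskip\noindent{\bf Step 3} (Truncated costs). Fix $i$ and put $L=K^iL_0$, so that
$q_L=K^{i/2}q_{L_0}$. From now on ``slab'' means an interval of level $i$ or the remainder.
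Give each slab $J$ an environment $\omega^J$ on all of $\R^d$. In the coordinates of that slab,
it equals the patchwork of the base slabs inside $J$, and is independently resampled outside.
The $\omega^J$ are i.i.d.

Use the norm of Lemma \ref{norm} at scale $L$. Since $d\ge2$, we can choose $v\in\ker\rho$
with $\|v\|=1$. Let $z^{(1)}$ be the orthogonal coordinate of $z$ along $v$, and put
$b_1=12db$. The \emph{column} of $(s,z)$ is $\lfloor z^{(1)}/b_1\rfloor$. At this scale use a
lattice $\Lambda$ that contains $b_1v$.

Let $\hat a_\circ^J(z,z')$ be defined like $\hat a^J(z,z')$, but with the cost $a_O$ for the
tube
$$O=\{(s,z''):|z''^{(1)}-z^{(1)}|<b_1/2\}.$$
It depends only on the points of $\omega^J$ in the column of $z$ and the two adjacent columns.
With $\psi_-=\psi(3,z'-z)-\tau$ and $\psi_+=\psi(\frac12,z'-z)+\tau$, define
$$T_\circ^J:=(\hat a_\circ^J\vee\psi_-)\wedge\psi_+,\qquad
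T^J:=T_\circ^J\wedge(\hat a^J\vee\psi_-\vee b).$$
For all environments,
\begin{equation}\label{T}
\psi_-\le T^J\le T^J_\circ\le\psi_+,\qquad T^J=T^J_\circ\ \text{ wherever }T^J<b .
\end{equation}

The \emph{value} $Y$ of a sequence of $k\le4M$ slabs is the minimum over chains of
$\sum_JT^J(z_{J-1},z_J)$. Ties between chains are broken by a fixed enumeration. The chain
$z_J\equiv0$ costs at most $k\tau$. By \eqref{psi}, a minimizing chain therefore satisfies
\begin{equation}\label{budget}
\sum_J\big(|T^J(z_{J-1},z_J)|+\|z_J-z_{J-1}\|\big)\le Ck\tau .
\end{equation}

We claim that, if the sequence consists of $n\le4M$ base slabs in total, then
\begin{equation}\label{close}
\|Y-K^{-i/2}Z_n\|_2\le M^{-2}.
\end{equation}
By Lemma \ref{slab}, applied at both scales to the same patchwork, it suffices to compare $Y$
with $\min\sum_J\hat a^J$. Suppose that $\mathcal H_N$ occurs and all $\zeta_J\le\tau/2$. This
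event has probability at least $1-M^{-20}$. Call a step $(z,z')$ \emph{tame} if
$\|z\|,\|z'\|\le M^2$ and its displacement has $g\le N^{0.6}$.

On a tame step, Lemma \ref{net}(2) gives $\psi_-\le\hat a^J\le\psi_+$. Hence
$T^J\ge\hat a^J$, with equality if $\hat a^J\ge b$. Suppose $\hat a^J<b$, and let $(s,z'')$
belong to the set $G$ of this step. By \eqref{legs}, Lemma \ref{net}(2) applies to the two legs
through this point. It gives
$$b+1\ge\|z''-z\|/(2d)-\tau-C\ln(M+\|z''-z\|).$$
So $\|z''-z\|<b_1/2$, and $G\subset O$. By Lemma \ref{basic}(2), we conclude that
$0\le T^J-\hat a^J\le1/q_L$ on every tame step.

A minimizing chain for $\hat a$ is tame by Lemmas \ref{slab} and \ref{chain}. A minimizing
chain for $T$ is also tame. Indeed, by \eqref{budget} it has $\|z_J\|\le CM\tau$, and its steps
satisfy $\hat a^J\wedge\psi_+\le T^J\le CM\tau$. On $\mathcal H_N$, either bound implies
$g=O(q_L+N^{0.55})$. So the two minima differ by $o(1)$ on our event. Their $L^4$ norms are at
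most $CM\tau$, by \eqref{budget} and Lemmas \ref{slab} and \ref{chain}. H\"older's inequality
on the complementary event now proves \eqref{close}.

\medskip\noindent{\bf Step 4} (Averaging). By \eqref{T} and the sublinearity of $\psi$, the
least cost of crossing any $r$ slabs from $z$ to $z'$ lies between $\psi(3r,z'-z)-r\tau$ and
$\psi(r/2,z'-z)+r(\tau+1)$. The extra $1$ accounts for rounding to $\Lambda$. This gives two
deterministic rules.
\begin{itemize}
\item[(a)] Between given endpoints, any $6r$ slabs cost at most $Cr\tau$ more than any $r$
slabs.
\item[(b)] Any $r$ slabs realize any displacement in $\Lambda$ of norm at most $r/2$ at cost at
most $Cr\tau$.
\end{itemize}

Fix $(n,I)$, let $Y$ be the value, and put $b_2=2b_1b^4$. Let $\vartheta$ and $\kappa$ be
independent, and uniform on $\{0,\dots,b^4-1\}$ and $\{0,\dots,b_2-1\}$. Form the
\emph{modified sequence} as follows. Translate all environments in $I$ by $\vartheta b_1v$.
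Then insert $b_2$ fresh slabs before $I$ and $b_2+\kappa$ fresh slabs after $I$. Call its value
$Y'$. Let $Y^+$ be the value of the original sequence with $13b_2$ fresh slabs inserted on each
side of $I$. Since $26b_2\le K$, these sequences consist of at most $3M$ base slabs.

We have
\begin{equation}\label{sand}
Y^+-Cb_2\tau\le Y'\le Y+Cb_2\tau .
\end{equation}
For the upper bound, use (b) in the inserted slabs to follow the translation. For the lower
bound, use (a) to imitate the inserted slabs of the modified sequence, and (b) to undo the
translation and to cross any unused slabs.

Put $R=(Y-Y^+)_+$. For a fixed position of $I$, the number of base slabs after $I$ varies with
$n$. So \eqref{drop} and \eqref{close}, applied to the two insertions, give
\begin{equation}\label{R}
\langle R^2\rangle\le Cb_2\tau,\qquad\text{and hence}\qquad
\langle(Y-Y')^2\rangle\le Cb_2^2\tau^2\le CK\tau^2/b .
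\end{equation}
Let $f_J:=\E(Y'|\G,\omega^J)$. Projections are contractions. By \eqref{close} and \eqref{R},
the bound \eqref{one} is therefore reduced to
\begin{equation}\label{last}
\sum_{J\subset I}\langle\Var(f_J|\G)\rangle\le CK\tau^3b^{-1/4}.
\end{equation}

\medskip\noindent{\bf Step 5} (One slab). Fix $J\subset I$. We change the modified sequence in
three ways. Let $Y_J^\circ$ be its value when $T^J$ is replaced by $T_\circ^J$. Let
$Y_J^{(0)}$ be its value when slab $J$ is deleted. Let $Y_J^{(6)}$ be its value when slab $J$ is
replaced by six fresh slabs.

By (a) and (b), both $Y'$ and $Y_J^\circ$ lie in the interval
$[Y_J^{(6)}-C\tau,\,Y_J^{(0)}+C\tau]$, which does not depend on $\omega^J$. Let $W_J$ be its
length. By \eqref{drop} and \eqref{close},
\begin{equation}\label{W2}
\sum_{J\subset I}\langle W_J^2\rangle\le CK\tau^2 .
\end{equation}

Let $\Phi(r)$ be the expected value, given $\G$, when $I$ is replaced by $r$ i.i.d.\ slabs. Then
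$$\overline W:=\E(W_J|\G)=2C\tau+\frac1{b_2}\sum_{k=0}^{b_2-1}
\big(\Phi(K+2b_2+k-1)-\Phi(K+2b_2+k+5)\big)$$
is the same for all $J$. The sum telescopes to twelve terms. As in \eqref{sand}, each of them is
within $\overline R+Cb_2\tau$ of $\Phi(K)$, where $\overline R=\E(R|\G)$. Thus
\begin{equation}\label{Wbar}
\overline W\le C\tau+C\overline R/b_2 .
\end{equation}

Call $J$ \emph{regular} if the minimizing chain of the modified sequence pays less than $b$ in
slab $J$. In that case, by \eqref{T}, the same chain is minimizing for $Y_J^\circ$, and
$Y^\circ_J=Y'$. Let $l_J$ be the column in which this chain enters slab $J$, minus $\vartheta$.
This is the column in the coordinates of the untranslated $\omega^J$. Put $l_J^\circ=l_J$ if $J$
is regular. Otherwise define $l_J^\circ$ in the same way from the minimizing chain for
$Y_J^\circ$. Let
$$\nu_J(l):=\E\big(W_J1_{\{l_J^\circ=l\}}\,\big|\,\G,\omega^J\big),\qquad
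\mathcal R_J:=\{l\in\mathbb Z:\nu_J(l)>\overline W/b\}.$$

Since $W_J$ does not depend on $\omega^J$, we have $\sum_l\nu_J(l)=\overline W$. Translations
preserve the law of the environments. So, given $\G$, the pair $(W_J,l_J^\circ+\vartheta)$ is
independent of $\vartheta$. Hence $\E(\nu_J(l)|\G)\le\overline Wb^{-4}$. It follows that
\begin{equation}\label{rare}
\#\mathcal R_J\le b,\qquad\P(l\in\mathcal R_J|\G)\le b^{-3}\quad\text{for all }l .
\end{equation}
Given $\G$, the sets $\mathcal R_J$ are independent, because each is a function of its own
$\omega^J$.

Let $f_J^\circ=\E(Y_J^\circ|\G,\omega^J)$. Resampling column $l$ of $\omega^J$ raises
$Y_J^\circ$ by at most $W_J1_{\{|l-l_J^\circ|\le1\}}$. So it raises $f_J^\circ$ by at most
$\nu_J(l-1)+\nu_J(l)+\nu_J(l+1)$. The Efron--Stein inequality over columns gives
$$\Var(f_J^\circ|\G)\le9\,\E\Big(\sum_l\nu_J(l)^2\Big|\G\Big)
\le9\overline W^2/b+9\overline W\,\E\big(W_J1_{\{l_J^\circ\in\mathcal R_J\}}\big|\G\big).$$
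Moreover
$$0\le f_J^\circ-f_J\le\E\big(W_J1_{\{J\text{ not regular}\}}\big|\G,\omega^J\big)\le\overline W .$$
Call $J$ a \emph{hit} if $l_J\in\mathcal R_J$, and \emph{bad} if it is a hit or is not regular.
Combining the last two displays with \eqref{Wbar},
\begin{equation}\label{fJ}
\Var(f_J|\G)\le C\overline W^2/b+C\overline W\,\overline R/b_2
+C\tau\,\E\big(W_J1_{\{J\text{ bad}\}}\big|\G\big).
\end{equation}

\medskip\noindent{\bf Step 6} (Bad slabs are rare). By \eqref{budget}, the minimizing chain of a
modified sequence pays $b$ or more in at most $CMK^{-i}\tau/b$ slabs. For fixed $n$ and
$\kappa$, the law of the modified sequence does not depend on $I$. Different intervals $I$
occupy disjoint positions in it. Therefore
$$\langle\#\{J\subset I\text{ not regular}\}\rangle\le CK\tau/b .$$

Let $r=\lceil\sqrt b\rceil$. At most $K/r+1$ hits are not followed by another hit within $r$
slabs. By \eqref{psi} and \eqref{T}, a regular step has norm at most $2d(b+\tau+3)\le b_1$. It
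therefore changes the column by at most one. So if $J<J'\le J+r$ are both hits, then either one
of $J,\dots,J'-1$ is not regular, or $\operatorname{dist}(\mathcal R_J,\mathcal R_{J'})\le r$.
By \eqref{rare} and independence, the latter has conditional probability at most
$(2r+1)b^{-2}$. Consequently
$$\langle\#\{J\subset I\text{ bad}\}\rangle
\le C\Big(\frac Kr+\frac{rK\tau}b+\frac{Kr^2}{b^2}\Big)\le CK\tau b^{-1/2}.$$
By \eqref{W2} and the Cauchy--Schwarz inequality,
$$\sum_J\langle W_J1_{\{J\text{ bad}\}}\rangle\le CK\tau^{3/2}b^{-1/4}.$$
By \eqref{R} and \eqref{Wbar}, $\langle\overline W^2\rangle\le C\tau^2$ and
$\langle\overline W\,\overline R\rangle/b_2\le C\tau^{3/2}b_2^{-1/2}$. Summing \eqref{fJ} over
$J$ now gives \eqref{last}. This proves \eqref{one}, hence \eqref{goal} and the lemma. \eop

\section{Appendix}

\begin{lemma}\label{hom}
Suppose that a solution $w$ of \eqref{KPP} has depth $y\ge1$ at $(0,x)$. Then
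$1-w(t,x')\le e^{-ct}$ for all $t\ge Cy$ and $|x'-x|\le1$.
\end{lemma}
\pf Since $F\ge0$, by comparison we may assume $\xi\equiv\ei$ and $x=0$. Put
$\lambda=(m-1)\ei/4$. Choose $w_0\in(0,1)$ such that $\ei\,F(w)\ge2\lambda w$ on $[0,w_0]$.
Choose a ball about $0$ on which $-\frac12\Delta$ has principal Dirichlet eigenvalue at most
$\lambda$. Let $\varphi\ge0$ be the eigenfunction, with maximum $1$.

At time $1$ we have $w\ge ce^{-y}\varphi$, with $c\le w_0$. The function
$ce^{-y+\lambda(t-1)}\varphi$ is a subsolution as long as it is at most $w_0$. So
$w\ge w_0\varphi$ at some time before $Cy$.

By Aronson and Weinberger \cite{AW}, the solution of the homogeneous KPP equation started from
$w_0\varphi$ tends to $1$ uniformly on $B(0,c't)$, for some $c'>0$. Hence, for $t\ge Cy$, we
have $w\ge1/2$ on $[t/2,t]\times B(0,ct)$. The function $1-w$ solves the heat equation with
killing rate $\ei\,F(w)/(1-w)\ge\ei(1-p_1)w$. The Feynman--Kac formula on $[t/2,t]$ gives
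$$1-w(t,x')\le e^{-\ei(1-p_1)t/4}+\Pi_{x'}\Big(\sup_{s\le t/2}|B_s|\ge ct\Big).$$
This proves the lemma after adjusting the constants. \eop

\end{document}
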